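# Approximately amenable C\*-algebras are nuclear

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every approximately amenable C\*-algebra is nuclear, and hence amenable. This answers a question of Ghahramani and Loy from 2004 and confirms a conjecture of Choi, Ghahramani and Zhang. The same conclusion holds for pseudo-amenable and for approximately semi-amenable C\*-algebras. The main tool is an exact factorization theorem: certain finite-rank operators that annihilate the commutant of a C\*-algebra are sums of five commutators between elements of that algebra and trace-class operators.

## 1. Introduction

A Banach algebra $A$ is *approximately amenable* [GL04] if every continuous derivation $D$ from $A$ into a dual Banach $A$-bimodule has the form
$$D(a)=\lim_\nu\,(a\cdot x_\nu-x_\nu\cdot a)\qquad(a\in A),$$
the limit being in norm. It is *approximately semi-amenable* [GL16, GL19] if every such derivation has the form $D(a)=\lim_\nu(a\cdot x_\nu-y_\nu\cdot a)$. It is *pseudo-amenable* [GZ] if there is a net $(m_\nu)$ in the projective tensor product $A\hat\otimes A$ such that $a\cdot m_\nu-m_\nu\cdot a\to0$ and $\mu(m_\nu)a\to a$ for all $a\in A$. Here $\mu$ is the multiplication map. None of these nets is required to be bounded.

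Connes [C78] and Haagerup [H] proved that a C\*-algebra is amenable if and only if it is nuclear. Ghahramani and Loy asked whether an approximately amenable C\*-algebra must be amenable [GL04, §9]; see also [GZ, §5]. Choi, Ghahramani and Zhang put forward a positive answer as a tentative conjecture [CGZ, §1].

### Previous results

The following cases were known.

- Ozawa's argument [O] shows that $B(\ell^2)$ and $\prod_n M_n(\mathbb C)$ are not approximately amenable.
- If $\Gamma$ is a discrete group and $C_r^*(\Gamma)$ is approximately amenable, then $\Gamma$ is amenable [CGZ, Corollary 7.3].
- Zhang [Z] settled the question for type I von Neumann algebras in 2025. He noted that it was open for general von Neumann algebras.
- In 2026, Naderi and Zhang [NZ] extended the group result to a class of discrete quantum groups, under covariance and trace hypotheses.

Approximate amenability and pseudo-amenability are known to be equivalent in the presence of a bounded approximate identity [GZ, GSZ]; we do not use this. For non-self-adjoint operator algebras, approximate amenability does not imply amenability [Ch].

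### New results

**Theorem A.** *For a C\*-algebra $A$, the following are equivalent.*

(a) *$A$ is nuclear.*

(b) *$A$ is amenable.*

(c) *$A$ is approximately amenable.*

(d) *$A$ is pseudo-amenable.*

(e) *$A$ is approximately semi-amenable.*

(f) *For some non-zero Banach algebra $B$, the algebra $A\hat\otimes B$ has one of the properties in* (c), (d), (e).

The new assertion is that each of (c)–(f) implies (a). We do not assume that $A$ is separable or unital, or that it has a trace.

**Corollary.**

1. *A von Neumann algebra is approximately amenable if and only if it is a finite direct sum of matrix algebras over abelian von Neumann algebras.*
2. *For non-zero C\*-algebras $A$ and $B$, the Banach algebra $A\hat\otimes B$ is approximately amenable if and only if both $A$ and $B$ are.*

Part 1 follows from Theorem A and Wassermann's description of the nuclear von Neumann algebras [W]. Part 2 follows from Theorem A and the amenability of tensor products of amenable algebras [J, Proposition 5.4]. The "if" direction of part 2 fails for general Banach algebras [GL16].

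### The method

To cover (e) and (f), we adapt an argument of Ghahramani and Loy in [GL16, §3]. They slice an unbounded net in a tensor product and obtain a semi-inner approximation $a\cdot x_\nu-y_\nu\cdot a$. They then dispose of the defect $x_\nu-y_\nu$ by writing each test vector *exactly* as a product. Exactness matters because the set of vectors on which an unbounded net of operators tends to zero need not be closed.

We slice against the trace-class operators of a representation. This produces an unbounded net of maps that tends to zero on each commutator $[a,t]$, where $a\in A$ and $t$ is of trace class. To prove nuclearity we need information about the weak closure of $A$, which cannot be obtained by approximation. The following theorem supplies the necessary exact factorization.

**Theorem B.** *Let $A\subset B(H)$ be a C\*-algebra containing $1$, and suppose that $M=A''$ is a factor of type $\mathrm{II}_\infty$ or $\mathrm{III}$. There is a non-zero projection $p\in M$ with the following property. If $r=prp$ has finite rank and $\operatorname{Tr}(ry)=0$ for all $y\in M'$, then*
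$$r=\sum_{j=1}^5[a_j,t_j]$$
*for some $a_j\in A$ and trace-class operators $t_j$ on $H$.*

Section 3 carries out the slicing and Section 4 proves Theorem B. Sections 5 and 6 give two ways of extracting a conditional expectation from an unbounded net. Section 7 proves Theorem A.

## 2. Notation and quoted results

We write $S_1(H)$ and $S_2(H)$ for the trace-class and Hilbert–Schmidt operators. Inner products are linear in the first variable, and $\zeta\otimes\bar\eta$ is the operator $\xi\mapsto\langle\xi,\eta\rangle\zeta$.

For a von Neumann algebra $P\subset B(H)$, the predual $P_*$ is a $P$-bimodule under $(y\psi z)(x)=\psi(zxy)$. The restriction map
$$\rho:S_1(H)\to P_*,\qquad \rho(t)(x)=\operatorname{Tr}(tx),$$
is a $P$-bimodule map and a quotient map of Banach spaces. The algebra $P$ is *injective* if there is a norm-one projection of $B(H)$ onto $P$.

Besides basic von Neumann algebra theory, including Kaplansky's density theorem, we use the following results.

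**(K1) Cohen–Hewitt factorization** [HR, Theorem 32.22]. Let $R$ be a Banach algebra with a bounded left approximate identity, and let $X$ be a left Banach $R$-module. Every element of the closed linear span of $R\cdot X$ is a single product $a\cdot x$.

**(K2) The non-commutative Lusin theorem** ([Sai]; [T, Theorem II.4.15]). Let $A\subset B(H)$ be a C\*-algebra containing $1$. Let $U\in A''$ be a unitary, $e\in A''$ a projection, $\omega$ a normal state and $\varepsilon>0$. There are a unitary $u\in A$ and a projection $e'\le e$ in $A''$ with $ue'=Ue'$ and $\omega(e-e')<\varepsilon$.

**(K3) Injectivity** ([C76]; [T, Chapter XV]). Injectivity is invariant under isomorphism. It passes to commutants, to weak closures of increasing unions, and to crossed products by $\mathbb Z$. A factor with a non-zero injective corner is injective. A von Neumann algebra $Q\subset B(L)$ with a faithful normal tracial state $\tau$ is injective if $\tau$ extends to a state $\Omega$ on $B(L)$ such that $\Omega(yT)=\Omega(Ty)$ for all $y\in Q$ and $T\in B(L)$.

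**(K4) Nuclearity.** If $\pi(A)''$ is injective for every factor representation $\pi$ of $A$, then $A$ is nuclear. Indeed, an irreducible representation of $A\otimes_{\max}B$ restricts to a factor representation of $A$. When $M$ is injective, the product map on $M\odot M'$ is continuous for the minimal tensor norm [BO, §§3.8, 9.3].

**(K5) Discrete decomposition** ([C73]; [T, Chapter XII]). A σ-finite factor of type $\mathrm{III}_\lambda$, $0\le\lambda<1$, is a crossed product $N\rtimes\mathbb Z$ with $N$ semifinite.

**(K6) Connes–Størmer transitivity** ([CS]; see [HS] for non-separable preduals). If $\varphi,\psi$ are normal states on a σ-finite factor of type $\mathrm{III}_1$, then $\inf_u\|\psi-u\varphi u^*\|=0$, the infimum being over its unitaries.

**(K7) Sakai's Radon–Nikodym theorem** [Sak, Theorem 1.24.3]. If $0\le\psi\le\chi$ in $P_*$, then $\psi=c\chi c$ for some $c\in P$ with $0\le c\le1$.

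**(K8) The Powers–Størmer inequality** [PS]. For positive trace-class operators $h,k$, we have $\|h^{1/2}-k^{1/2}\|_2^2\le\|h-k\|_1$.

## 3. Slicing

Let $A^\#$ denote the unitization of a Banach algebra $A$. We use the usual actions $a\cdot(b\otimes c)=ab\otimes c$ and $(b\otimes c)\cdot a=b\otimes ca$. Say that $A$ has **property (D)** if there are nets $(m_\nu)$ and $(n_\nu)$ in $A^\#\hat\otimes A^\#$ such that
$$\|a\cdot m_\nu-n_\nu\cdot a\|\to0,\qquad\|a\mu(m_\nu)-a\|\to0\qquad(a\in A).$$

The next lemma adapts arguments of [GL16, §3] and [GL19, §2].

**Lemma 3.1.** *Approximately amenable, approximately semi-amenable and pseudo-amenable Banach algebras have property* (D). *If $B\ne0$ and $A\hat\otimes B$ has property* (D), *then so does $A$.*

*Proof.* In the pseudo-amenable case, take $n_\nu=m_\nu$ and note that $a\mu(m_\nu)-\mu(m_\nu)a\to0$.

Approximate amenability implies approximate semi-amenability, so assume the latter. Let $X=\ker\mu\subset A^\#\hat\otimes A^\#$, and regard $D(a)=a\otimes1-1\otimes a\in X$ as a derivation into $X^{**}$. For a finite set $F\subset A$, consider the subspace
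$$\{(a\cdot x-y\cdot a)_{a\in F}:x,y\in X\}\subset X^F.$$
A functional annihilating this subspace also annihilates the corresponding tuples with $x,y\in X^{**}$. By hypothesis it therefore annihilates $(D(a))_{a\in F}$. By Hahn–Banach, this tuple lies in the norm closure of the subspace. Taking $m=1\otimes1-x$ and $n=1\otimes1-y$ gives (D).

Now suppose that $A\hat\otimes B$ has (D). Put $C=A^\#\hat\otimes B^\#$, and let $\tilde m_\nu,\tilde n_\nu\in C\hat\otimes C$ be the images of the given nets under the natural map. For $g\in(B^\#)^*$, define a bounded map $T_g:C\hat\otimes C\to A^\#\hat\otimes A^\#$ by
$$T_g\big((a\otimes b)\otimes(a'\otimes b')\big)=g(bb')\,a\otimes a'.$$
Choose $b_0\in B$ and $f\in(B^\#)^*$ with $f(b_0)=1$. Set $m_\nu=T_{f(b_0\,\cdot)}(\tilde m_\nu)$ and $n_\nu=T_{f(\cdot\,b_0)}(\tilde n_\nu)$. For $a\in A$,
$$a\cdot m_\nu-n_\nu\cdot a=T_f\big((a\otimes b_0)\cdot\tilde m_\nu-\tilde n_\nu\cdot(a\otimes b_0)\big)\to0,$$
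$$a\mu(m_\nu)=(\mathrm{id}\otimes f)\big((a\otimes b_0)\mu(\tilde m_\nu)\big)\to a.\qquad\square$$

**Lemma 3.2.** *Let $A$ be a C\*-algebra with property* (D). *Let $\pi$ be a non-degenerate representation of $A$ on $H$, put $P=\pi(A)'$, and let $\rho:S_1(H)\to P_*$ be the restriction map. There is a net of linear maps $\theta_\nu:S_1(H)\to S_1(H)$ such that, for every $t\in S_1(H)$:*

**(T1)** $\theta_\nu(ytz)=y\theta_\nu(t)z$ *for all $y,z\in P$;*

**(T2)** $\|\theta_\nu([a,t])\|_1\to0$ *for all $a\in\pi(A)+\mathbb C1$;*

**(T3)** $\|\rho(\theta_\nu(t))-\rho(t)\|\to0$.

*Proof.* Extend $\pi$ unitally to $A^\#$ and suppress it from the notation. For $m=\sum_k a_k\otimes b_k$, put
$$\Theta_m(t)=\sum_k b_kta_k.$$
Then $\|\Theta_m(t)\|_1\le\|m\|\|t\|_1$, and
$$\Theta_{a\cdot m}(t)=\Theta_m(ta),\qquad\Theta_{m\cdot a}(t)=\Theta_m(at).$$
Let $\theta_\nu=\Theta_{m_\nu}$ and $\theta'_\nu=\Theta_{n_\nu}$. Property (T1) is clear.

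Write $\approx$ between nets whose difference tends to zero in trace norm. By (D),
$$\theta_\nu(ta)\approx\theta'_\nu(at)\qquad(a\in A,\ t\in S_1(H)).\tag{3.1}$$
By (K1), applied on each side, every $t\in S_1(H)$ has the form $t=bsa$ with $a,b\in A$ and $s\in S_1(H)$. Three applications of (3.1) give
$$\theta_\nu(bsa)\approx\theta'_\nu(abs)\approx\theta_\nu(sab)\approx\theta'_\nu(bsa).$$
Thus $\theta_\nu(t)\approx\theta'_\nu(t)$ for every $t$, and (3.1) yields (T2).

Finally, $\operatorname{Tr}(\theta_\nu(t)y)=\operatorname{Tr}(t\mu(m_\nu)y)$ for $y\in P$, and $t\mu(m_\nu)=bs\,a\mu(m_\nu)\to t$ in trace norm. This proves (T3). $\square$

## 4. Proof of Theorem B

In this section $A$ and $M$ are as in Theorem B, and $P=M'$. We first write $r$ as a rapidly convergent series of commutators. We then move the terms into orthogonal corners, where a few elements of $A$ can handle all of them at once. The first lemma provides the corners.

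**Lemma 4.1.** *There are contractions $w_0,w_1,\dots\in A$ such that $w_k^*w_l=0$ for $k\ne l$ and $\bigcap_k\ker(1-w_k^*w_k)\ne\{0\}$.*

*Proof.* We first find pairwise orthogonal positive contractions $c_k\in A$, a non-zero projection $e\in M$, and unitaries $U_k\in M$ such that
$$U_keU_k^*\le g_k:=1_{\{1\}}(c_k)\qquad(k\ge0).\tag{4.1}$$

*Suppose that $M$ has type $\mathrm{III}$.* Since $A$ is infinite-dimensional, it contains a self-adjoint element with infinite spectrum. Functional calculus gives pairwise orthogonal positive contractions $c_k$, each equal to $1$ on a non-empty relatively open subset of that spectrum. Hence $g_k\ne0,1$.

Any two σ-finite projections of $M$ different from $0$ and $1$ are unitarily equivalent. Indeed, both lie strictly below a σ-finite projection, all of whose non-zero subprojections are equivalent. Choosing a non-zero σ-finite subprojection of each $g_k$ therefore gives (4.1).

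*Suppose that $M$ has type $\mathrm{II}_\infty$*, with trace $\operatorname{tr}$. Let $x\in A_+$ have support projection $f$ of infinite trace, and put $B=\overline{xAx}$. We claim that $B$ contains a positive contraction $c$ and a positive element $x'$ such that $cx'=0$, $\operatorname{tr}(1_{\{1\}}(c))\ge1$, and the support of $x'$ has infinite trace.

Choose orthogonal projections $e_+,e_-\le f$, each of trace $2$. The algebra $B$ is weakly dense in $fMf$, so there are self-adjoint contractions $b_\gamma\in B$ converging strongly to $e_+-e_-$. Take a continuous $\chi:[-1,1]\to[0,1]$ vanishing on $[-1,2/3]$, with $\chi(1)=1$. Then $\chi(\pm b_\gamma)\to e_\pm$ strongly. By lower semicontinuity of the trace, some $b=b_\gamma$ satisfies
$$\operatorname{tr}\big(1_{[2/3,1]}(b)\big)\ge1,\qquad\operatorname{tr}\big(1_{[2/3,1]}(-b)\big)\ge1.$$
The element $b$ commutes with $f$. Replacing $b$ by $-b$ if necessary, we may assume that $f1_{[-1,0]}(b)$ has infinite trace.

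Let $c=\kappa(b)$, where $\kappa:[-1,1]\to[0,1]$ is continuous, vanishes on $[-1,1/3]$, and equals $1$ on $[2/3,1]$. Put $z=(\tfrac13-b)_+\in B+\mathbb C1$ and $x'=zxz\in B$. Then $cz=0$, and the support of $x'$ is $f1_{[-1,1/3)}(b)$. This proves the claim.

Start with $x_0=1$ and apply the claim to $x_k$ to obtain $c_k$ and $x_{k+1}$. For $l>k$ we have $c_l\in\overline{x_{k+1}Ax_{k+1}}$, so $c_kc_l=0$. Also $\operatorname{tr}(g_k)\ge1$. Projections of equal finite trace are unitarily equivalent, so any $e$ of trace $1$ satisfies (4.1) for suitable $U_k$.

*In either case*, choose a normal state $\omega$ with $\omega(e)=1$. Repeated use of (K2) gives projections $e=e_{-1}\ge e_0\ge e_1\ge\cdots$ and unitaries $u_k\in A$ with
$$u_ke_k=U_ke_k,\qquad\omega(e_{k-1}-e_k)<2^{-k-2}.$$
Then $e_\infty=\bigwedge_k e_k\ne0$. Put $w_k=c_ku_k$. We have $w_k^*w_l=0$ for $k\ne l$, and by (4.1),
$$w_k^*w_ke_\infty=u_k^*c_k^2U_ke_\infty=u_k^*U_ke_\infty=e_\infty.\qquad\square$$

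Fix these $w_k$. Put
$$d=\sum_{k\ge0}2^{-k-1}(1-w_k^*w_k)\in A,$$
and let $p\in M$ be the projection onto $\ker d$. Then $p\ne0$ and
$$w_k^*w_kp=p=pw_k^*w_k\qquad(k\ge0).\tag{4.2}$$
Let $\mathcal F$ be the space of finite-rank operators $t$ with $t=ptp$, and put
$$\mathcal Z=\{r\in\mathcal F:\operatorname{Tr}(ry)=0\text{ for all }y\in P\}.$$

**Lemma 4.2.** *For each $r\in\mathcal Z$ there are contractions $b_k\in A$ and operators $t_k\in\mathcal F$ such that*
$$r=\sum_{k\ge0}[pb_kp,t_k],\qquad\sum_{k\ge0}2^k\|t_k\|_1<\infty.$$

*Proof.* Suppose that $r$ has rank at most $n$. By the singular value decomposition, $r=\sum_{j=1}^n\zeta_j\otimes\bar\eta_j$, where $\zeta_j,\eta_j\in pH$ have norm at most $\|r\|_1^{1/2}$. Put $\zeta=(\zeta_j)$ and $\eta=(\eta_j)$ in $H^n$.

Let $E=(E_{jl})$ be the projection onto the closure of $\{(y\zeta_j)_j:y\in P\}$. Its entries are contractions in $pMp$, and $E\zeta=\zeta$. Since $\sum_j\langle y\zeta_j,\eta_j\rangle=\operatorname{Tr}(ry)=0$ for $y\in P$, we also have $E\eta=0$. Put $t_{jl}=\zeta_l\otimes\bar\eta_j$. Then $\|t_{jl}\|_1\le\|r\|_1$, and
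$$\sum_{j,l}[E_{jl},t_{jl}]=\sum_j(E\zeta)_j\otimes\bar\eta_j-\sum_l\zeta_l\otimes\overline{(E\eta)_l}=r.$$
By Kaplansky's theorem, we can approximate each $E_{jl}$ in the strong\* topology by a contraction $b_{jl}\in A$. The remainder
$$r-\sum_{j,l}[pb_{jl}p,t_{jl}]=\sum_{j,l}[E_{jl}-pb_{jl}p,t_{jl}]$$
lies in $\mathcal Z$, has rank at most $2n^2$, and can be made arbitrarily small in trace norm.

We iterate this step, starting from $r^{(0)}=r$. Put $n_0=n$, $n_{s+1}=2n_s^2$ and $N_s=n_0^2+\dots+n_s^2$. These numbers are known in advance. We can therefore arrange that, for $s\ge1$, the $s$-th remainder $r^{(s)}$ has rank at most $n_s$ and satisfies $\|r^{(s)}\|_1\le2^{-s-N_s}$.

Enumerate the commutators in the order in which they are produced. Those produced from $r^{(s)}$ have indices $k<N_s$. For $s\ge1$ their contribution to $\sum_k2^k\|t_k\|_1$ is thus at most $2^{N_s}\|r^{(s)}\|_1\le2^{-s}$. Since $r^{(s)}\to0$, the series of commutators sums to $r$. $\square$

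*Proof of Theorem B.* Let $r\in\mathcal Z$, and take $b_k,t_k$ from Lemma 4.2. Put
$$r_k=[pb_kp,t_k],\qquad\tilde r=\sum_{k\ge0}w_kr_kw_k^*.$$
The computations below use (4.2) and the relations $w_k^*w_l=0$ for $k\ne l$.

*Step 1: $r-\tilde r$ is a sum of two commutators.* First,
$$[w_0^*,w_0r]=r-w_0rw_0^*.\tag{4.3}$$
Let $R_k=\sum_{l>k}r_l$. Then $R_k=pR_kp$ and $\sum_k2^k\|R_k\|_1\le\sum_l2^l\|r_l\|_1<\infty$. We may therefore define
$$v=\sum_{k\ge0}2^{-k}w_{k+1}w_k^*\in A,\qquad T=\sum_{k\ge0}2^kw_kR_kw_{k+1}^*\in S_1(H).$$
Since $R_{k-1}-R_k=r_k$ for $k\ge1$ and $R_0=r-r_0$,
$$[v,T]=\sum_{k\ge0}\big(w_{k+1}R_kw_{k+1}^*-w_kR_kw_k^*\big)=\tilde r-w_0rw_0^*.\tag{4.4}$$

*Step 2: $\tilde r$ is a commutator up to two error terms.* Put
$$b=\sum_k2^{-k}w_kb_kw_k^*\in A,\qquad S=\sum_k2^kw_kt_kw_k^*\in S_1(H).$$
Then
$$[b,S]=\sum_kw_k[b_k,t_k]w_k^*=\tilde r+\alpha-\beta,\tag{4.5}$$
where
$$\alpha=\sum_kw_k(1-p)b_kt_kw_k^*,\qquad\beta=\sum_kw_kt_kb_k(1-p)w_k^*.$$

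*Step 3: each error term is a commutator.* The operators $w_kp$ are partial isometries with orthogonal ranges. Hence $q=\sum_kw_kpw_k^*$ is a projection, and $qw_k=w_kp$.

The set $\mathcal R=\{a\in A:qa=0\}$ is a closed right ideal of a C\*-algebra, so it has a bounded left approximate identity. The space $X=S_1(H)q$ is a left Banach $\mathcal R$-module.

For all $k\ge0$ and $n\ge1$ we have $qw_kd^{1/n}=w_kpd^{1/n}=0$, so $w_kd^{1/n}\in\mathcal R$. Also $b_kt_kw_k^*\in X$, because $t_kw_k^*q=t_kpw_k^*=t_kw_k^*$. Since $d^{1/n}\to1-p$ strongly,
$$(w_kd^{1/n})(b_kt_kw_k^*)\longrightarrow w_k(1-p)b_kt_kw_k^*$$
in trace norm. Thus $\alpha$ lies in the closed linear span of $\mathcal R\cdot X$.

By (K1), $\alpha=at$ with $a\in\mathcal R$ and $t\in X$. Now $ta=tqa=0$, so $\alpha=[a,t]$. The operator $\beta^*$ has the same form as $\alpha$, with $b_k^*,t_k^*$ in place of $b_k,t_k$. Hence $\beta$ is also a commutator of the required kind.

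Combining (4.3)–(4.5) gives
$$r=[w_0^*,w_0r]-[v,T]+[b,S]-\alpha+\beta,$$
a sum of five commutators. $\square$

## 5. An injectivity criterion for finite algebras

Taking absolute values of almost central functionals and normalizing, as in [CGZ, NZ], produces a central state but loses control of its restriction to the algebra. We keep that control by using a nearest-point projection in $S_2$ in place of scalar normalization. The passage through Hilbert–Schmidt operators to a hypertrace follows Connes [C76].

For a self-adjoint contraction $x$, let $u_x=(x-i)(x+i)^{-1}$ be its Cayley transform. The identity $[u_x,k]=2i(x+i)^{-1}[x,k](x+i)^{-1}$ gives
$$\|[x,k]\|_s\le\|[u_x,k]\|_s\le2\|[x,k]\|_s\qquad(s=1,2).\tag{5.1}$$

The next estimate is of a known type. Its proof follows the method of Ricard [R].

**Lemma 5.1.** *If $x$ is a self-adjoint contraction and $h$ is a self-adjoint trace-class operator, then $\|[x,h_+^{1/2}]\|_2^2\le4\|[x,h]\|_1$.*

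*Proof.* Let $e$ be the support of $h_+$. Put $\xi=h_+^{1/2}$, $x_1=exe$ and $x_2=ex(1-e)$. Decomposing into blocks gives
$$\|[x,\xi]\|_2^2=\|[x_1,\xi]\|_2^2+2\|\xi x_2\|_2^2.$$
We have $[x_1,h_+]=e[x,h]e$. By (5.1) and (K8),
$$\|[x_1,\xi]\|_2^2\le\|[u_{x_1},\xi]\|_2^2\le\|[u_{x_1},h_+]\|_1\le2\|[x,h]\|_1.$$
We also have $e[h,x](1-e)=h_+x_2+x_2h_-$. Since $\operatorname{Tr}(x_2^*x_2h_-)\ge0$,
$$\|\xi x_2\|_2^2\le\operatorname{Tr}\big(x_2^*(h_+x_2+x_2h_-)\big)\le\|[x,h]\|_1.\qquad\square$$

**Proposition 5.2.** *Let $Q\subset B(L)$ be a von Neumann algebra with a faithful normal tracial state $\tau$, generated by a set $\mathcal X$ of self-adjoint contractions. Suppose that a net $(h_\nu)$ in $S_1(L)$, not necessarily bounded, satisfies*
$$\|[x,h_\nu]\|_1\to0\quad(x\in\mathcal X),\qquad\big\|\operatorname{Tr}(h_\nu\,\cdot)|_Q-\tau\big\|\to0.$$
*Then $Q$ is injective.*

*Proof.* Restriction $S_1(L)\to Q_*$ is a quotient map. After adding a net that tends to zero in trace norm, we may assume that $\operatorname{Tr}(h_\nu\,\cdot)|_Q=\tau$. After taking real parts, we may also assume that $h_\nu=h_\nu^*$. Put $\xi_\nu=(h_\nu)_+^{1/2}$. By Lemma 5.1 and (5.1),
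$$\|u_x\xi_\nu u_x^*-\xi_\nu\|_2\to0\qquad(x\in\mathcal X).\tag{5.2}$$

Consider the non-empty closed convex set
$$\mathcal C=\{\zeta\in S_2(L):\|y\zeta\|_2^2\le\tau(y^*y)\text{ for all }y\in Q\}.$$
Because $\tau$ is a trace, $\mathcal C$ is invariant under $\zeta\mapsto u\zeta u^*$ for every unitary $u\in Q$. The nearest-point projection $\Pi:S_2(L)\to\mathcal C$ therefore commutes with these maps. It is also $1$-Lipschitz. Hence (5.2) holds with $\eta_\nu=\Pi(\xi_\nu)$ in place of $\xi_\nu$.

We claim that
$$\langle y\eta_\nu,\eta_\nu\rangle=\tau(y)\qquad(y\in Q).\tag{5.3}$$
Fix $\nu$ and write $\xi=\xi_\nu$. Since $\xi^2\ge h_\nu$, the functional $y\mapsto\langle y\xi,\xi\rangle$ on $Q$ dominates $\tau$. It therefore equals $\tau(D\,\cdot)$ for some $D\in L^1(Q,\tau)$ with $D\ge1$. Put $\eta=D^{-1/2}\xi$. Then $\langle y\eta,\eta\rangle=\tau(y)$ for $y\in Q$, and in particular $\eta\in\mathcal C$. It remains to show that $\eta=\Pi(\xi)$.

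Let $e_n=1_{[1,n]}(D)$ and $g_n=(D^{1/2}-1)e_n\in Q_+$. Then $g_n\eta=e_n(\xi-\eta)\to\xi-\eta$ in $S_2(L)$. For $\zeta\in\mathcal C$,
$$|\langle g_n\eta,\zeta\rangle|\le\|g_n^{1/2}\eta\|_2\,\|g_n^{1/2}\zeta\|_2\le\tau(g_n)=\langle g_n\eta,\eta\rangle.$$
Letting $n\to\infty$ gives $\operatorname{Re}\langle\xi-\eta,\zeta-\eta\rangle\le0$ for all $\zeta\in\mathcal C$. This characterizes the nearest point, and (5.3) follows.

Let $\Omega$ be a weak\* cluster point of the states $T\mapsto\langle T\eta_\nu,\eta_\nu\rangle$ on $B(L)$. Then $\Omega|_Q=\tau$, and $\Omega$ is invariant under conjugation by each $u_x$, $x\in\mathcal X$. Consequently the unital \*-algebra
$$\{y\in Q:\Omega(yT)=\Omega(Ty)\text{ for all }T\in B(L)\}$$
contains every $u_x$. By Cauchy–Schwarz, both $|\Omega(yT)|$ and $|\Omega(Ty)|$ are at most $\|T\|\tau(y^*y)^{1/2}$ for $y\in Q$. The algebra is therefore strongly closed, and so equals $Q$. By (K3), $Q$ is injective. $\square$

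## 6. Two lemmas on type III factors

For type $\mathrm{III}_1$ we use one more exact factorization, this time in the predual. It will turn a bound at a single functional into a bound on the whole predual.

**Lemma 6.1.** *Let $P$ be a σ-finite factor of type $\mathrm{III}_1$. There is a non-zero $\varphi\in P_*^+$ such that every $\psi\in P_*^+$ with $\|\psi\|\le1$ has the form $\psi=y\varphi y^*$, where $y\in P$ and $\|y\|\le2$.*

*Proof.* Fix a normal state $\varphi_0$ and isometries $v_0,v_1,\dots\in P$ with orthogonal ranges. Put
$$\varphi=\sum_{k\ge0}4^{-k}v_k\varphi_0v_k^*.$$
Set $\psi_0=\psi$. Given $\psi_k\ge0$ with $\|\psi_k\|\le16^{-k}$, use (K6) to choose a unitary $u_k\in P$ such that $\psi_k-\|\psi_k\|u_k\varphi_0u_k^*$ has norm at most $16^{-k-1}$. Let $\psi_{k+1}$ be the positive part of this difference. Then
$$\|\psi_{k+1}\|\le16^{-k-1},\qquad\psi_k\le16^{-k}u_k\varphi_0u_k^*+\psi_{k+1}.$$
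With $y_0=\sum_k2^{-k}u_kv_k^*$, it follows that
$$\psi\le\sum_k16^{-k}u_k\varphi_0u_k^*=y_0\varphi y_0^*.$$
Since $\|y_0\|\le2$, (K7) completes the proof. $\square$

The next lemma is related to the theorem of Bunce and Paschke on quasi-expectations [BP]. Here the bimodule map is only assumed to be non-zero; it may vanish on $P$.

**Lemma 6.2.** *Let $P$ be a σ-finite factor of type $\mathrm{III}$, contained unitally in a C\*-algebra $\mathcal B$. If there is a non-zero bounded $P$-bimodule map $E:\mathcal B\to P$, then there is a norm-one projection of $\mathcal B$ onto $P$.*

*Proof.* Normalize so that $\|E\|=1$. For $n\ge2$, choose a contraction $X_n\in\mathcal B$ such that $x=E(X_n)$ has norm greater than $1-1/n$. Let $x=u|x|$ be the polar decomposition. The projection $1_{[1-1/n,1]}(|x|)$ is non-zero, so it equals $vv^*$ for an isometry $v\in P$. The contraction $T_n=v^*u^*X_nv$ satisfies $E(T_n)=v^*|x|v$, and hence $\|E(T_n)-1\|\le1/n$.

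Define contractions $F_n:\mathcal B\to P$ by $F_n(X)=E(T_nX)$. For $y\in P$ we have $F_n(y)=E(T_n)y\to y$. Any point-weak\* cluster point of $(F_n)$ is the required projection. $\square$

## 7. Proof of Theorem A

The equivalence of (a) and (b) is the Connes–Haagerup theorem. Condition (b) clearly implies (c), (e) and, taking $B=\mathbb C$, (f). It implies (d) because an amenable algebra has a bounded approximate diagonal. By Lemma 3.1, each of (c)–(f) implies that $A$ has property (D).

Assume, then, that $A$ has property (D). Let $\pi$ be a factor representation of $A$, and put $M=\pi(A)''$. By (K4) it suffices to prove that $M$ is injective. This is clear if $M$ has type I.

In the other cases we represent $M$ faithfully and normally on a convenient Hilbert space $H$, put $P=M'$, and take the maps $\theta_\nu$, $\nu\in I$, from Lemma 3.2. By (K3) it suffices to show that $P$ is injective.

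### 7.1. The case where $M$ has type $\mathrm{II}_1$

Take $H=L^2(M)$, with trace vector $\xi$ and conjugation $J$. Put $t=\xi\otimes\bar\xi$, so that $\rho(t)$ is the tracial state of $P=JMJ$.

For a self-adjoint contraction $a\in\pi(A)$ we have $JaJ\xi=a\xi$, and so $[JaJ,t]=[a,t]$. By (T1) and (T2),
$$\|[JaJ,\theta_\nu(t)]\|_1=\|\theta_\nu([a,t])\|_1\to0.$$
These elements $JaJ$ generate $P$. By (T3) and Proposition 5.2, $P$ is injective.

### 7.2. The case where $M$ has type $\mathrm{II}_\infty$ or $\mathrm{III}$

Take $H$ to be the GNS space of a normal state of $M$. This representation is faithful because $M$ is a factor. The cyclic vector is separating for $P$, so $P$ is a σ-finite factor, of type II or III.

Apply Theorem B to $\pi(A)+\mathbb C1$, obtaining a projection $p\in M$. As before, let $\mathcal F$ be the space of finite-rank operators $t=ptp$. It is a $P$-bimodule. Theorem B and (T2) give
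$$r\in\mathcal F,\quad\rho(r)=0\quad\Longrightarrow\quad\|\theta_\nu(r)\|_1\to0.\tag{7.1}$$

**Claim.** *Let $f\in P$ be a projection, and let $Q\subset fPf$ be a von Neumann subalgebra with unit $f$. Suppose that there is a unit vector $\zeta\in pH$ whose vector state $\omega$ on $P$ satisfies $\omega(f)=1$, is faithful on $Q$, and satisfies $y\omega=\omega y$ for all $y\in Q$. Then $Q$ is injective.*

To prove the claim, put $t=\zeta\otimes\bar\zeta$ and $h_\nu=\theta_\nu(t)$. Since $t=ftf$, (T1) gives $h_\nu=fh_\nu f$. For $y\in Q$ we have $[y,t]\in\mathcal F$ and $\rho([y,t])=y\omega-\omega y=0$. By (T1) and (7.1), $\|[y,h_\nu]\|_1\to0$. By (T3), the restrictions of $\operatorname{Tr}(h_\nu\,\cdot)$ to $Q$ converge in norm to the faithful tracial state $\omega|_Q$. Proposition 5.2, applied on $fH$, proves the claim.

We also note that if $M$ has type III, then *every positive normal functional on $P$ is given by a vector in $pH$*. Indeed, $P$ acts faithfully on $pH$, with properly infinite commutant $pMp$. This representation is therefore unitarily equivalent to its countably infinite multiple.

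There are now three possibilities for $P$.

**(i) $P$ has type II.** Let $\operatorname{tr}$ be a faithful normal semifinite trace on $P$, and choose a non-zero $\zeta_0\in pH$. Its vector functional is $\operatorname{tr}(D\,\cdot)$ for some positive $D\in L^1(P,\operatorname{tr})$. For small $\varepsilon>0$, the projection $f=1_{[\varepsilon,\infty)}(D)$ is non-zero and has finite trace. The vector
$$\zeta=\operatorname{tr}(f)^{-1/2}\,(D^{-1/2}f)\,\zeta_0\in pH$$
gives the state $\operatorname{tr}(f\,\cdot)/\operatorname{tr}(f)$. By the claim, $fPf$ is injective. Hence $P$ is injective by (K3).

**(ii) $P$ has type $\mathrm{III}_\lambda$ with $0\le\lambda<1$.** By (K5), write $P=N\rtimes\mathbb Z$. Let $\operatorname{tr}$ be a faithful normal semifinite trace on $N$, and let $E_N:P\to N$ be the canonical normal conditional expectation.

For a non-zero projection $f\in N$ of finite trace, define a normal state on $P$ by
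$$\omega(x)=\operatorname{tr}(fE_N(x)f)/\operatorname{tr}(f).$$
It satisfies $\omega(f)=1$, is faithful on $fNf$, and satisfies $y\omega=\omega y$ for $y\in fNf$. It is given by a vector in $pH$. By the claim, $fNf$ is injective.

The algebras $fNf+\mathbb C(1-f)$ form an increasing net with weakly dense union in $N$. By (K3), $N$ is injective, and hence so is $P$.

**(iii) $P$ has type $\mathrm{III}_1$.** For each $\psi\in P_*$, choose $t_\psi\in\mathcal F$ with $\rho(t_\psi)=\psi$. This is possible because $\psi$ is a linear combination of four positive functionals.

Let $\varphi$ be as in Lemma 6.1, and put $c_\nu=\|\theta_\nu(t_\varphi)\|_1$. By (T3), $\liminf_\nu c_\nu\ge\|\varphi\|>0$. Passing to a tail of the net, we may assume that $\inf_\nu c_\nu>0$.

If $\psi=y\varphi y^*$ with $y\in P$, then (7.1) applies to $t_\psi-yt_\varphi y^*$. Together with (T1), this gives
$$\limsup_\nu c_\nu^{-1}\|\theta_\nu(t_\psi)\|_1\le\|y\|^2.$$
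Now decompose an arbitrary $\psi\in P_*$ into four positive functionals, each of norm at most $\|\psi\|$. Lemma 6.1 and another application of (7.1) give
$$\limsup_\nu c_\nu^{-1}\|\theta_\nu(t_\psi)\|_1\le16\|\psi\|\qquad(\psi\in P_*).\tag{7.2}$$

Let $\mathcal U$ be an ultrafilter on $I$ containing all tails. Put $\mathcal B=\ell^\infty(I,B(H))$, which contains $B(H)$ as the constant families. For $T=(T_\nu)\in\mathcal B$ and $\psi\in P_*$, consider
$$\lim_{\nu\to\mathcal U}c_\nu^{-1}\operatorname{Tr}\big(\theta_\nu(t_\psi)T_\nu\big).\tag{7.3}$$
By (7.2), this limit exists and has modulus at most $16\|\psi\|\|T\|$. By (7.1), it does not depend on the choice of $t_\psi$, so it is linear in $\psi$. There is therefore a bounded linear map $E:\mathcal B\to(P_*)^*=P$ such that (7.3) equals $\psi(E(T))$.

For $y,z\in P$, the operator $zt_\psi y\in\mathcal F$ represents $z\psi y$. By (T1),
$$\psi(E(yTz))=(z\psi y)(E(T))=\psi(yE(T)z).$$
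Thus $E$ is a $P$-bimodule map.

Choose contractions $T_\nu\in B(H)$ with $\operatorname{Tr}(\theta_\nu(t_\varphi)T_\nu)=c_\nu$. Then $\varphi(E((T_\nu)))=1$, so $E\ne0$. By Lemma 6.2, there is a norm-one projection of $\mathcal B$ onto $P$. Its restriction to $B(H)$ shows that $P$ is injective.

Thus every factor representation of $A$ generates an injective von Neumann algebra. By (K4), $A$ is nuclear. $\square$
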